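\documentclass[10pt]{amsart}
\usepackage{latexsym,amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\K}{{\mathcal K}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cd}{\,\cdot\,}
\newcommand{\bdy}{{\partial\K}}
\newcommand{\ext}{{\R^n\backslash\K}}
\newcommand{\Lb}{\underline{L}}
\newcommand{\dn}{\partial_{\mathbf n}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Global existence exterior to almost every obstacle]
{Global existence for quasilinear wave equations exterior to almost
every smooth obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

This article concerns small solutions of quasilinear wave equations
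outside a compact obstacle in dimensions $n\ge4$. The known global
existence theorems restrict the obstacle so that local energy decays
at an integrable rate, and this rules out stably trapped rays. We show
that for data in a Gevrey class, global existence holds outside almost
every smooth obstacle, with no hypothesis on its rays. The proof has
two parts. We show that logarithmic decay of local energy suffices for
the nonlinear problem, and that almost every obstacle has the required
decay.

We now set up the problem. By an \emph{obstacle} we mean the closure
$\K\subset\{|x|<1\}$ of a nonempty open set with smooth boundary, such
that $\ext$ is connected. We consider
\begin{equation}\label{main}
\begin{cases}
\Box u=Q(u,u',u''),\quad (t,x)\in\R_+\times\ext,\\
u(t,\cd)|_\bdy=0,\\
u(0,\cd)=f,\quad \partial_tu(0,\cd)=g,
\end{cases}
\end{equation}
where $\Box=\partial_t^2-\Delta$, $u'=(\partial_tu,\nabla_xu)$, and
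\[
Q(u,u',u'')=A(u,u')+B^{\alpha\beta}(u,u')\partial_\alpha\partial_\beta u,
\qquad B^{\alpha\beta}=B^{\beta\alpha}.
\]
The indices $\alpha,\beta$ are summed from $0$ to $n$. We assume that
$A$ vanishes to second order and $B$ to first order at the origin. If
$n=4$, we also assume H\"ormander's condition \cite{Hormander}
\begin{equation}\label{restriction}
(\partial_u^2A)(0,0)=0.
\end{equation}

The equation determines every $\partial_t^ku(0,\cd)$ from $f$ and $g$.
The data are called \emph{compatible} if all of these functions vanish
on $\bdy$, which is automatic if $f$ and $g$ vanish near $\K$. For
$s>1$ and $H\ge1$, let
\[
\|f\|_{s,H}=\sup_\mu\frac{\|\partial^\mu f\|_\infty}{H^{|\mu|}|\mu|!^s}.
\]
The Gevrey class $G^s$ consists of the functions for which one of these
norms is finite. Its compactly supported members are dense in
$C_0^\infty$. We say that $Q\in G^s$ if $A$ and $B$ belong to $G^s$
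near the origin, as they do when they are analytic.

We say that $\K$ has \emph{global existence in $G^s$} if for every
$Q\in G^s$ as above and all $H,R\ge1$ there is an $\eps_0>0$ with the
following property. Whenever $f,g$ are compatible, vanish for $|x|>R$,
and satisfy
\begin{equation}\label{small}
\|f\|_{s,H}+\|g\|_{s,H}\le\eps\le\eps_0,
\end{equation}
the problem \eqref{main} has a unique solution
$u\in C^\infty([0,\infty)\times\ext)$.

To define ``almost every'', fix an arbitrary obstacle $\K$. Let
$\Sigma=\bdy$, let $\mathbf e$ be the unit normal pointing into $\ext$,
and let $c_0$ be so small that $(y,z)\mapsto y+z\mathbf e(y)$ embeds
$\Sigma\times(-4c_0,4c_0)$ in $\{|x|<1\}$. For $h\in C^\infty(\Sigma)$
with $|h|\le2c_0$, let $\K_h$ be the obstacle bounded by
$\{y+h(y)\mathbf e(y)\}$. Let $\Sigma_j$ be a maximal
$2^{-j}$-separated subset of $\Sigma$. Fix
$\chi\in C_0^\infty(\{|x|<2\})$ with $0\le\chi\le1$ and $\chi=1$ for
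$|x|\le1$, and set
\begin{equation}\label{random}
h=h_0+\sum_{j\ge j_0}2^{-j^{3/2}}\sum_{y\in\Sigma_j}
\xi_{j,y}\,\chi(2^j(\cd-y)).
\end{equation}
Here $h_0$ is any smooth function with $|h_0|\le c_0$, the $\xi_{j,y}$
are independent and uniformly distributed in $[0,1]$, and $j_0\ge1$ is
so large that the series is always at most $c_0/2$. The series converges
in $C^\infty$, uniformly in the $\xi_{j,y}$. Our main result is the
following.

\begin{theorem}\label{thm1}
Let $n\ge4$. For every obstacle $\K$ and every $h_0$, almost surely the
obstacle $\K_h$ has global existence in $G^s$ for all $s>1$.
\end{theorem}

In particular, the obstacles with this property are dense in the
$C^\infty$ topology. Since $h_0$ is arbitrary, the exceptional $h$ near
$0$ form a shy set in the sense of \cite{HSY}.

Theorem \ref{thm1} follows at once from the next two theorems. Let
$R(\tau)=(-\Delta-\tau^2)^{-1}$, $\operatorname{Im}\tau>0$, be the
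Dirichlet resolvent on $\ext$, and let $\B_a=\{x\in\ext:|x|<a\}$. For
$n\ge3$, it is classical that $R(\tau)$, viewed as an operator on
$L^2(\B_{10})$, extends continuously to $\operatorname{Im}\tau\ge0$;
see \cite{Vainberg}, \cite{Burq}. Put
\[
\RR(\lambda)=1+\sup_{-\lambda\le\tau\le\lambda}
\|R(\tau)\|_{L^2(\B_{10})\to L^2(\B_{10})}.
\]

\begin{theorem}\label{thm2}
Let $n\ge4$ and $s>1$. Every obstacle for which
\begin{equation}\label{subexp}
\log\RR(\lambda)=o(\lambda^{1/s}),\qquad\lambda\to\infty,
\end{equation}
has global existence in $G^s$. The solutions satisfy
$\|u'(t,\cd)\|_2\lesssim\eps$ and
\[
|u'(t,x)|\lesssim\eps\la t\ra^{1/16}\la x\ra^{-(n-1)/2}\la t-|x|\ra^{-3/4}.
\]
\end{theorem}

\begin{theorem}\label{thm3}
For each $n\ge3$ there is a constant $A_n$ such that, for every $\K$
and $h_0$, the obstacle $\K_h$ almost surely satisfies
$\log\RR(\lambda)\le(\log\lambda)^{A_n}$ for all large $\lambda$.
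\end{theorem}

Burq \cite{Burq} proved that $\log\RR(\lambda)=O(\lambda)$ for every
obstacle. By Theorem \ref{thm2}, any improvement in the power of
$\lambda$ in this universal bound yields global existence in some
Gevrey class. Growth of the form $\log\RR(\lambda)\approx\lambda^b$
corresponds to local energy decay at the rate $(\log t)^{-1/b}$ with
the loss of one derivative; see \cite{Burq}, \cite{BD}.

Our starting point is the theorem of Metcalfe and Sogge \cite{MS4}, who
proved global existence for \eqref{main} outside star-shaped obstacles.
They expected the same to hold whenever local energy decays rapidly
enough. Earlier high dimensional results for star-shaped or nontrapping
obstacles are in \cite{ST}, \cite{MS}, \cite{MS2}, \cite{DMSZ}. Trapped
rays were first admitted in \cite{MS3}; see also \cite{HM}. These papers
require exponential or fast polynomial decay with a finite loss of
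derivatives, as in the unstable configurations of Ikawa \cite{Ikawa}.

That requirement cannot in general be met by perturbing the obstacle.
A periodic reflected ray whose linearized Poincar\'e map has distinct
nonreal eigenvalues of modulus one persists under small smooth
perturbations. Under a nonresonance condition it carries quasimodes
with errors $O(\lambda^{-\infty})$ \cite{Ralston}, so that $\RR$ grows
faster than every power. Stable trapping has been expected to cause
nonlinear instability \cite{Keir}, and it is noted in \cite{BCPS} that
logarithmic decay is too slow for the known proofs of global existence.
Kehle and Moschidis \cite{KM} have proved such an instability, in the
form of growth of Sobolev norms, on Schwarzschild--AdS backgrounds.

As for Theorem \ref{thm3}, Lafontaine, Spence and Wunsch \cite{LSW}
showed that the resolvent of any obstacle is polynomially bounded
outside a set of frequencies of small measure. We need a bound at every
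frequency. We obtain it from a quantitative statement about
eigenfunctions of generic domains; qualitative results of this type are
in \cite{Uhlenbeck}, \cite{PZ}.

Unlike \cite{MS4}, we need smallness in a Gevrey norm and not merely in
a Sobolev norm. We do not know whether the exceptional set in Theorem
\ref{thm1} is empty. We also do not treat Neumann conditions, or the
null condition in three dimensions.

Two estimates drive the proofs. The first, Proposition \ref{propExt},
is a weighted localized energy estimate up to time $T$. Frequencies
below $C(\log T)^s$ cost only a small power of $T$ by \eqref{subexp},
and higher frequencies are negligible if the solution is uniformly of
class $G^s$ in time. The weights make the coefficients of the equation
integrable in time, and this in turn preserves the Gevrey regularity.
Only $\partial_t$ is applied to high order, so $\bdy$ need not be of
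Gevrey class.

The second, Proposition \ref{propEig}, says that eigenfunctions of a
random bounded domain cannot be too small on any component of the
boundary. Smallness which survives all of the perturbations in
\eqref{random} forces the Dirichlet-to-Neumann map to be nearly block
diagonal with respect to the level sets of the normal derivative. A
certain explicit bilinear form on plane waves must then have small
rank, and comparing two of its Schatten norms shows that it does not.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main estimates on $\R_+\times\R^n$}

In this section and the next two, $n\ge4$ and the initial time is a
fixed $t_0\ge20$. We write $r=|x|$ and $q=t-r$. All functions of $(t,x)$
to be estimated vanish where $q\le10$. Set
\[
m=\min(\la x\ra,q)\approx\frac{\la x\ra q}{t},\qquad
|v|_*=|v'|+\frac{|v|}{m}.
\]
If $v$ is defined on $\R^n$ or vanishes on $\bdy$, Hardy's inequalities
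at $r=0$ and at $q=0$ give
\begin{equation}\label{hardy}
\||v|_*\|_2\lesssim\|v'\|_2.
\end{equation}
With $t$ ranging over $[t_0,T]$, and $x$ over $\R^n$ or $\ext$, let
\begin{gather*}
\|v\|_{LE_T}=\|q^{3/4}\la x\ra^{-1/2}|v|_*\|_{L^2_{t,x}},\qquad
\|v\|_{Y_T}=\sup_t\|q^{3/4}|v|_*\|_2+\|v\|_{LE_T},\\
\|F\|_{Y_T^*}=\|t^{3/4}m^{1/2}F\|_{L^2_{t,x}}.
\end{gather*}

The first estimate combines three familiar multipliers: a fractional
conformal multiplier \cite{LS}, \cite{DR}, a ghost weight
\cite{Alinhac}, and a localized energy multiplier \cite{MS}.

\begin{proposition}\label{propFree}
Let $0<\delta<1/4$, and let $\Box w=F$ on $[t_0,\infty)\times\R^n$ with
vanishing data. Then
\begin{equation}\label{free}
\sup_t\|q^{3/4}|w|_*\|_2
+\|t^{-\delta}q^{3/4}\la x\ra^{-1/2}|w|_*\|_{L^2_{t,x}}
\lesssim\|t^{3/4+\delta}m^{1/2}F\|_{L^2_{t,x}}.
\end{equation}
In particular, $\|w\|_{Y_T}\lesssim T^{2\delta}\|F\|_{Y_T^*}$.
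\end{proposition}

\begin{proof}
By density we may take $F$ smooth. Regard $\psi=r^{(n-1)/2}w$ as a
function of $(t,r)$ with values in $L^2(S^{n-1})$. Let
$L=\partial_t+\partial_r$, $\Lb=\partial_t-\partial_r$, and
\[
e=r^{-2}\Bigl(|\nabla_\omega\psi|^2+\tfrac{(n-1)(n-3)}4|\psi|^2\Bigr).
\]
For any functions $a,b$ of $(t,r)$,
\begin{multline}\label{identity}
2\la r^{(n-1)/2}F,aL\psi+b\Lb\psi\ra
=\Lb(a|L\psi|^2+be)+L(b|\Lb\psi|^2+ae)\\
-(\Lb a)|L\psi|^2-(Lb)|\Lb\psi|^2
+\Bigl(\frac{2(a-b)}r-La-\Lb b\Bigr)e.
\end{multline}
We take $a=\kappa(t+r)^{3/2}+\gamma\phi$ and
$b=\kappa q^{3/2}-\gamma\phi$, where
\[
\kappa=1+q^{-\delta}+t^{-\delta},\qquad
\gamma=\tfrac\delta3q^{3/2}t^{-\delta},\qquad
\phi=1-(1+r)^{-\delta}.
\]
Then $a\approx t^{3/2}$ and $b\approx q^{3/2}$. Since
$-\Lb\kappa\ge2\delta q^{-1-\delta}$, $-L\kappa=\delta t^{-1-\delta}$,
$\Lb\gamma\le\delta t^{3/2}q^{-1-\delta}$ and $L\gamma=-\delta\gamma/t$,
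we have
\[
-\Lb a\ge\delta t^{3/2}q^{-1-\delta}+\gamma\phi',\qquad
-Lb\ge\gamma\phi'.
\]
In the coefficient of $e$, the terms containing $\kappa$ have a
nonnegative sum. Indeed, $L\kappa,\Lb\kappa\le0$, and concavity of the
square root gives
$2((t+r)^{3/2}-q^{3/2})/r\ge3((t+r)^{1/2}+q^{1/2})$. The remaining terms
equal $4\gamma\phi/r-2\partial_r(\gamma\phi)\ge2\gamma\phi'$. Hence the
second line of \eqref{identity} is
\[
\gtrsim t^{-2\delta}\Bigl(t^{3/2}m^{-1}|L\psi|^2
+q^{3/2}\la r\ra^{-1}(|\Lb\psi|^2+e)\Bigr).
\]

Integrate \eqref{identity} in $t$ and $r$. There is no boundary term at
$r=0$, because the fluxes are $O(r^{n-3})$. Apply the Schwarz inequality
on the left, using $q^{3/2}\la r\ra\lesssim t^{3/2}m$. This proves
\eqref{free} with $|w'|+|w|/r$ in place of $|w|_*$. Next,
\[
\int q^{-1/2}|\psi|^2\,dr=4\int q^{1/2}\la\psi,\partial_r\psi\ra\,dr,
\]
so the left side is at most $16\int q^{3/2}|\partial_r\psi|^2dr$. This
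controls $w/q$ in the first norm. In the second norm, $w/q$ occurs only
where $\la x\ra\approx t$, and there we integrate the fixed time bound
against $t^{-1-2\delta}dt$. The last assertion follows on replacing $F$
by $1_{t\le T}F$.
\end{proof}

As in \cite{KSS}, pointwise decay will come from the vector fields
$\{Z\}=\{\partial_\alpha,\,x_j\partial_k-x_k\partial_j\}$.

\begin{lemma}\label{lemSob}
Let $q(t,x)\ge10$, and let
$\mathcal A=\{y\in\ext:||y|-|x||\le3+m(t,x)/4\}$. Then, at $(t,x)$,
\[
m^{-1/2}|v|+|v'|+|v''|\lesssim\la x\ra^{-(n-1)/2}
\sum_{|\mu|\le n+1}\||Z^\mu v|_*(t,\cd)\|_{L^2(\mathcal A)}.
\]
\end{lemma}

The weights $\la y\ra$, $q$ and $m$ are comparable on $\mathcal A$ to
their values at $x$. For $|x|\le2$ the lemma is Sobolev's inequality on
$\B_3$. Otherwise it follows, as in \cite{Klainerman}, from Sobolev's
inequality on $S^{n-1}$ and the bound
$\sup_I|p|^2\lesssim\int_I(|I|^{-1}|p|^2+|I||p'|^2)\,dr$. One takes
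$|I|\approx m$ for $v$, and $|I|\approx1$ for its derivatives.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main estimates on $\R_+\times\ext$}

We keep the cutoff $\chi$ from \eqref{random}. It equals $1$ near $\K$.

\begin{lemma}\label{lemLip}
If $\lambda\ge1$ and $\tau,\tau'\in[-\lambda,\lambda]$, then
\[
\|R(\tau)-R(\tau')\|_{L^2(\B_6)\to L^2(\B_6)}
\lesssim\lambda^2\RR(\lambda)^2|\tau-\tau'|.
\]
\end{lemma}

\begin{proof}
Let $R_0$ be the free resolvent and $J=1-\chi$. In the upper half plane,
$RJ=(J-R[\Delta,\chi])R_0$ and $JR=R_0(J+[\Delta,\chi]R)$. Inserting
these into the resolvent identity gives Vodev's formula \cite{Vodev}
\begin{multline*}
R(\tau)-R(\tau')=(\tau^2-\tau'^2)R(\tau)(1-J^2)R(\tau')\\
+(J-R(\tau)[\Delta,\chi])(R_0(\tau)-R_0(\tau'))(J+[\Delta,\chi]R(\tau')).
\end{multline*}
After cutting off to $\B_6$, it extends to the real axis. By elliptic
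regularity and duality, the factors containing $[\Delta,\chi]$ have
norm $O(\lambda\RR(\lambda))$. The cutoff free resolvent is uniformly
Lipschitz, since it is the Fourier transform of the cutoff of
$1_{t>0}\sin(t\sqrt{-\Delta})/\sqrt{-\Delta}$, whose norm is
$O(\la t\ra^{1-n})$.
\end{proof}

The main linear estimate follows. Splitting at a frequency which is
logarithmic in $T$ is the usual way to prove logarithmic decay; compare
\cite{Burq}.

\begin{proposition}\label{propExt}
Assume \eqref{subexp}, and fix $N\ge0$, $H\ge1$ and $0<\eta\le1$. Let
$T\ge t_0+2$, and let $v\in C^\infty([t_0,T]\times\ext)$ vanish on
$\bdy$, for $q\le10$, and for $t$ near $t_0$. Suppose that
\begin{equation}\label{timeGevrey}
\sup_{t\le T}\|\partial_t^jv'(t,\cd)\|_2\le\Theta H^jj!^s,
\qquad0\le j\le3\log T+N+4.
\end{equation}
Then, with a constant independent of $T$,
\[
\sum_{|\mu|\le N}\|Z^\mu v\|_{Y_T}\lesssim\Theta
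+T^\eta\sum_{|\mu|\le N,\,|\nu|\le3}\|\partial^\nu Z^\mu\Box v\|_{Y_T^*}.
\]
\end{proposition}

\begin{proof}
Let $F=\Box v$ and $\delta=\eta/5$. We first show that for $j\le N+3$,
\begin{equation}\label{local}
\|t^{3/4}\partial_t^jv\|_{L^2([t_0,T-1]\times\B_6)}
\lesssim T^{-1}\Theta+T^{3\delta}\|\partial_t^jF\|_{Y_T^*}.
\end{equation}
Let $i=\lceil3\log T\rceil$. After enlarging $H$ and $\Theta$ by
constant factors, each of these $\partial_t^jv$ satisfies
\eqref{timeGevrey} up to order $i$. So it suffices to treat $j=0$ using
only those orders.

Extend $F$ by zero to $t\in\R$, and extend $v$ as the solution of the
Dirichlet problem with this source which vanishes for $t\le t_0$. By
conservation of energy, $\|v(t,\cd)\|_{L^2(\B_6)}\lesssim\Theta$ for
all $t$. Choose $\phi\in C_0^\infty((-2,2))$, equal to $1$ on $[-1,1]$,
with $|\phi^{(j)}|\le(Ci)^j$ for $j\le i+2$. Such a function is obtained
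by convolving a characteristic function with $i+2$ mollifiers of width
$\approx1/i$. Let $\Pi=\phi(D_t/\lambda)$, with $\lambda$ to be chosen.
Its convolution kernel $k$ has integral $1$, its higher moments vanish,
and $\int|t|^i|k(t)|\,dt\le(Ci/\lambda)^i$.

Put $d=Hi^s$. For $t\le T-1$ and all $t'\in\R$,
\[
\Bigl\|v(t+t')-\sum_{j<i}\frac{t'^j}{j!}\partial_t^jv(t)\Bigr\|_{L^2(\B_6)}
\lesssim\Theta\,(i+1)\frac{(d|t'|)^i}{i!}.
\]
For $|t'|\le1$ this is Taylor's theorem. For $|t'|\ge1$ we bound each
term separately and use $d\ge i$. Integrating against $k$ gives
$\|(v-\Pi v)(t)\|_{L^2(\B_6)}\lesssim\Theta(C_1d/\lambda)^i$ for an
absolute constant $C_1\ge1$. We take $\lambda=eC_1d\approx(\log T)^s$.
The last bound is then $O(\Theta T^{-3})$, so $v-\Pi v$ contributes
$O(T^{-1}\Theta)$ to \eqref{local}. Moreover, \eqref{subexp} gives
\begin{equation}\label{cheap}
\lambda^2\RR(2\lambda)^2\lesssim T^\delta.
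\end{equation}

To estimate $\Pi v$, let $w$ be the forward solution of
$\Box w=(1-\chi)F$ on $\R\times\R^n$. Then $z=v-(1-\chi)w$ is the
forward solution of the Dirichlet problem with source
$G=(2\chi-\chi^2)F-[\Delta,\chi]w$, which is supported in $|x|\le2$.
By \eqref{free},
\[
\|\la t\ra^{3/4-\delta}(|w|+|G|)\|_{L^2(\R\times\B_6)}
\lesssim T^\delta\|F\|_{Y_T^*}.
\]
In particular $G\in L^1_tL^2_x$. We take the Fourier--Laplace transform
in $t$ and pass to the real axis. On $\B_6$, the transform of $\Pi z$
is then $\phi(\tau/\lambda)R(\tau)\widehat G(\tau)$, where we have taken
$\phi$ even. A bounded Lipschitz multiplier acts boundedly on
$H^{3/4-\delta}(\R_\tau;L^2)$. By Lemma \ref{lemLip} and \eqref{cheap},
the multipliers $\phi(\tau/\lambda)R(\tau)$ and $\phi(\tau/\lambda)$
have norm $O(T^\delta)$ on this space. Thus
\[
\|\la t\ra^{3/4-\delta}\Pi v\|_{L^2(\R\times\B_6)}
\lesssim T^{2\delta}\|F\|_{Y_T^*},
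\]
and \eqref{local} follows.

Let $\Xi=T^{-1}\Theta+T^{3\delta}\sum_{|\nu|\le N+3}
\|\partial^\nu F\|_{Y_T^*}$. Since $\Delta v=\partial_t^2v-F$,
Caccioppoli's inequality and \eqref{local} bound
$t^{3/4}\partial_t^jv'$, $j\le N+1$, in $L^2([t_0,T-1]\times\B_5)$ by
$C\Xi$. We then apply the local energy inequality
\[
\|v'(t)\|_{L^2(\B_4)}\le\|v'(t-1)\|_{L^2(\B_5)}
+\int_{t-1}^t\|F(t')\|_{L^2(\B_5)}\,dt'
\]
to $\partial_t^jv$, which gives the same bound on $[t_0,T]\times\B_4$.
By elliptic regularity and Sobolev's inequality in $t$,
\[
\sum_{|\nu|\le N+2}\|t^{3/4}\partial^\nu v\|_{L^2([t_0,T]\times\B_3)}
+\sum_{|\nu|\le N+1}\sup_{t\le T}t^{3/4}\|\partial^\nu v\|_{L^2(\B_3)}
\lesssim\Xi.
\]
This controls $\chi Z^\mu v$ in $Y_T$ and $[\Delta,\chi]Z^\mu v$ in
$Y_T^*$. Since
$\Box(1-\chi)Z^\mu v=(1-\chi)Z^\mu F+[\Delta,\chi]Z^\mu v$ on $\R^n$,
Proposition \ref{propFree} finishes the proof.
\end{proof}

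%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thm2}}

We may assume $R\ge10$, and we move the initial time to $t_0=R+10$. Fix
\[
\sigma=s-1,\qquad\eta=\tfrac1{16},\qquad N=4n,\qquad M=N+64(N+2).
\]
By the standard local theory (see \cite[\S9]{KSS2}, \cite[\S6]{MS2}),
there is a unique smooth solution on a maximal interval $[t_0,T_*)$. It
vanishes for $q\le10$, and $T_*=\infty$ if
$\sum_{|\mu|\le M}\|\partial^\mu u'(t,\cd)\|_2$ remains sufficiently
small.

\begin{lemma}\label{lemData}
For every space-time multiindex $\mu$, we have
$|\partial^\mu u(t_0,x)|\le\eps C^{|\mu|+1}|\mu|!^s$.
\end{lemma}

\begin{proof}
The vector $V=\eps^{-1}(u,u')$ solves a system
$\partial_tV=\sum_jG_j(V)\partial_jV+G_0(V)$ whose coefficients are in
$G^s$ uniformly in $\eps$. A derivative of $V$ of order $k\ge1$ is a
universal polynomial, with nonnegative coefficients, in the components
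of $(\partial^\gamma G_j)(V)$ and of $\partial_x^\nu V$, $|\nu|\ge1$.
By induction on $k$, the factors of each monomial satisfy
$\sum|\gamma|+\sum(|\nu|-1)\le k-1$. At time $t_0$ we have
\[
|\partial^\gamma G_j|\le C^{|\gamma|+1}|\gamma|!\,|\gamma|!^\sigma,\qquad
|\partial_x^\nu V|\le C^{|\nu|}|\nu|!\,(|\nu|-1)!^\sigma.
\]
In each monomial, the factorials raised to the power $\sigma$ contribute
at most $k!^\sigma$. Without them, the polynomial is at most $C^kk!$ by
the method of majorants in the Cauchy--Kovalevskaya theorem.
\end{proof}

Write $U=(u,u',u'')$, $u_k=\partial_t^ku/k!$ and $U_k=\partial_t^kU/k!$.
Then $u_k$ vanishes on $\bdy$ and $\Box u_k=Q_k$, where $Q_0=Q(U)$ and
\begin{equation}\label{faa}
Q_k=\sum_{l=1}^k\frac1{l!}
\sum_{\substack{k_1+\dots+k_l=k\\k_i\ge1}}
Q^{(l)}(U)[U_{k_1},\dots,U_{k_l}],\qquad k\ge1.
\end{equation}
For a vector $V=(V^0,V^1,V^2)$ of the same type as $U$, let
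$|V|_\sharp=|V^0|/m+|V^1|+|V^2|$. Let $|V|_\flat=|V|_\sharp$ if $n=4$,
and $|V|_\flat=|V|$ if $n\ge5$. If $m^2|U|_\flat$ is small, then for
$l\ge2$,
\begin{equation}\label{structure}
|Q^{(l)}(U)[V_1,\dots,V_l]|\le C^ll!^s\,m|V_1|_\sharp|V_2|_\flat
\prod_{i\ge3}m^2|V_i|_\flat.
\end{equation}
This follows from $|V|\lesssim m|V|_\sharp$ unless $n=4$ and $l=2$. In
that case we also use \eqref{restriction} and $Q''(U)=Q''(0)+O(|U|)$.
As $Q$ vanishes to second order, the bound for $l=2$ holds for $Q'(U)V_1$
and $Q(U)$ as well, with $U$ in place of the missing arguments.

Take $\rho_3\le1$ small relative to the constant in Lemma \ref{lemData},
and let
\[
\rho_2=2^{-\sigma/2}\rho_3,\qquad\rho_1=2^{-\sigma}\rho_3,\qquad
c_k=\rho_1^k\,k!^{-\sigma}.
\]
Fix $T_1\in(t_0,T_*)$ and an integer $K\ge3\log T_1+M$. All constants
below are independent of $T_1$ and $K$. For $T\le T_1$, set
\[
\mathcal M(T)=\sum_{k\le K}c_k\sum_{|\mu|\le N}\|Z^\mu u_k\|_{Y_T},\qquad
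\mathcal S(T)=\sum_{k\le K}c_k\sum_{|\mu|\le M}
\sup_{t\le T}\|\partial^\mu u_k'\|_2.
\]
These are continuous in $T$, and they are $O(\eps)$ at $t_0$ by Lemma
\ref{lemData}. We assume that
\begin{equation}\label{boot}
\mathcal M(t)\le\eps^{3/4}t^\eta,\qquad\mathcal S(t)\le\eps^{3/4},
\qquad t_0\le t\le T,
\end{equation}
and prove that $\mathcal M(T)\lesssim\eps T^\eta$ and
$\mathcal S(T)\lesssim\eps$. For small $\eps$, continuity then gives
these bounds up to $T_1$. Their terms with $k=0$ show that $T_*=\infty$,
and with Lemma \ref{lemSob} they give the estimates in the theorem.

\smallskip\noindent\emph{Step 1: Decay.}
Lemma \ref{lemSob} and \eqref{boot} give
\begin{equation}\label{decay}
\sum_{k\le K}c_k\sum_{|\mu|\le N-n-1}
\|\la x\ra^{3/2}q^{3/4}|Z^\mu U_k|_\flat\|_\infty\lesssim\eps^{3/4}t^\eta.
\end{equation}
For $n\ge5$ we have used $m^{1/2}\la x\ra^{-2}\le\la x\ra^{-3/2}$.
Since $m^2\la x\ra^{-3/2}q^{-3/4}\lesssim t^{-1/4}$, it follows that
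\begin{equation}\label{tiny}
\sum_{k\le K}c_k\sum_{|\mu|\le N-n-1}
\|m^2|Z^\mu U_k|_\flat\|_\infty\lesssim\eps^{3/4}.
\end{equation}
Let $\beta(t)=\sum_{k\le K}c_k\|m|U_k|_\flat\|_\infty$. We apply Lemma
\ref{lemSob} again, now with the $LE$ norm. Since
$m\la x\ra^{-1}q^{-3/4}\lesssim t^{-3/4}$, we get
$\|t^{3/4}\beta\|_{L^2([t_0,T'])}\lesssim\eps^{3/4}T'^\eta$ for
$T'\le T$. The Schwarz inequality on dyadic intervals yields
\begin{equation}\label{integrable}
\int_{t_0}^T\beta(t)\,dt\lesssim\eps^{3/4}.
\end{equation}

\smallskip\noindent\emph{Step 2: Gevrey regularity in time.}
We use a decreasing radius, as is usual in analytic and Gevrey energy
estimates; see, e.g., \cite{LO}. With $C_2$ fixed below, let
\[
\rho(t)=\rho_3\exp\Bigl(-C_2\int_{t_0}^t\beta\Bigr),\qquad
w_k(t)=\rho(t)^kk!^{-\sigma}.
\]
By \eqref{integrable}, $\rho(t)\ge\rho_2$ if $\eps$ is small. Put
$E_k=\|u_k'\|_2$, $P_k=Q_k-Q'(U)U_k$, and
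\[
\mathcal G=\sum_{k<2K}w_{k+1}\||U_k|_\sharp\|_2,\qquad
\mathcal D=\sum_{k\le2K}(k+1)w_kE_k.
\]

Consider a term of \eqref{faa} with $l\ge2$ and $k\le2K$, and label its
indices so that $k_1$ is the largest. Then $k_1<2K$, and $k_i\le K$ for
$i\ge2$. We claim that
\begin{equation}\label{comb}
k!\ge(k_1+1)!\,\frac{l!}2\prod_{i\ge2}2^{k_i-1}k_i!.
\end{equation}
Indeed, $k!/(k_1+1)!$ is a product of $(l-2)+\sum_{i\ge2}(k_i-1)$
consecutive integers beginning with $k_1+2\ge3$. The first $l-2$ have
product at least $l!/2$. Any block of $k_i-1$ of them has product at
least $\prod_{j=2}^{k_i}(k_i+j)\ge2^{k_i-1}k_i!$. This proves
\eqref{comb}, and hence
$w_kl!^\sigma\le C^lw_{k_1+1}\prod_{i\ge2}c_{k_i}$.

We use \eqref{structure}, with $U_{k_1}$ in $L^2$ and the other factors
in $L^\infty$. The sum over $l$ converges by \eqref{tiny}, and so
\begin{equation}\label{remainder}
\sum_{k\le2K}w_k\|P_k\|_2\lesssim\beta\,\mathcal G.
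\end{equation}
By \eqref{hardy} and the elliptic estimate
$\|\nabla^2v\|_2\lesssim\|\Delta v\|_2+\|\nabla v\|_2$,
\[
\||U_k|_\sharp\|_2\lesssim E_k+(k+1)E_{k+1}+\|P_k\|_2
+\beta\||U_k|_\sharp\|_2.
\]
Thus $\mathcal G\lesssim\mathcal D+\beta\mathcal G$. Since $\beta$ is
small by \eqref{tiny}, we get $\mathcal G\lesssim\mathcal D$.

Now $u_k$ satisfies
\[
(\Box-B^{\alpha\beta}(u,u')\partial_\alpha\partial_\beta)u_k
=P_k+O(\beta(t)|u_k|_*),
\]
and $B^{\alpha\beta}(u,u')$ and its first derivatives are $O(\beta(t))$.
By the usual energy inequality, there are $\tilde E_k\approx E_k$ with
$\frac d{dt}\tilde E_k\lesssim\beta E_k+\|P_k\|_2$, uniformly in $k$.
Therefore, if $C_2$ is large enough,
\[
\frac d{dt}\sum_{k\le2K}w_k\tilde E_k
\le\sum_{k\le2K}\Bigl(k\frac{\rho'}\rho+C_2(k+1)\beta\Bigr)w_k\tilde E_k
=C_2\beta\sum_{k\le2K}w_k\tilde E_k.
\]
By \eqref{integrable} and Lemma \ref{lemData}, we obtain
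$E_k\lesssim\eps\rho_2^{-k}k!^\sigma$ for $k\le2K$.

For every $a>0$ we have $(k+j)!/k!\le(1+a)^k(1+1/a)^jj!$. Choosing
$(1+a)^s=2^{\sigma/4}$, we conclude that for some $H_1$,
\begin{equation}\label{top}
c_k\|\partial_t^ju_k'\|_2\lesssim\eps\,2^{-\sigma k/4}H_1^jj!^s,
\qquad j,k\le K,\quad t\le T.
\end{equation}

\smallskip\noindent\emph{Step 3: The bound for $\mathcal S$.}
Apply at most $M$ vector fields to a term of \eqref{faa}. The result is
a sum of $O(l^M)$ terms $Q^{(l+j)}(U)[\cdots]/l!$ with $j\le M$. Their
arguments are vector fields applied to $U_{k_1},\dots,U_{k_l}$ and to
$j$ copies of $U_0$. We have
\[
\frac{(l+j)!^s}{l!}\lesssim C^ll!^\sigma,\qquad
c_kl!^\sigma\le c_{k_1}\cdots c_{k_l},
\]
the latter because $l!\,k_1!\cdots k_l!\le k!$. So after applying
H\"older's inequality, the weighted sum over $k$ is bounded by a product
of weighted sums, one for each argument. The sum over $l$ converges when
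the sums of $L^\infty$ norms are small. We use this remark twice.

First consider $\partial^\mu Q_k$ with $|\mu|\le M-1$. Counting the
vanishing of $Q$ and $Q'$ at $0$, each term has at least two factors.
Each factor is controlled in $L^2+L^4$ by the norms in $\mathcal S$,
and all but one of them are controlled in $L^4\cap L^\infty$. Here the
undifferentiated $u_k$ lie in $L^{2n/(n-2)}\cap L^\infty\subset L^4$.
Hence $\sum_kc_k\|\partial^\mu Q_k\|_2\lesssim\eps^{3/2}$, even with the
supremum over $t$ inside the sum. Elliptic regularity gives
\[
\sum_{|\mu|\le M}\|\partial^\mu u_k'\|_2\lesssim
\sum_{j\le M}\|\partial_t^ju_k'\|_2
+\sum_{|\mu|\le M-1}\|\partial^\mu Q_k\|_2.
\]
Together with \eqref{top}, this shows that $\mathcal S(T)\lesssim\eps$.

\smallskip\noindent\emph{Step 4: The bound for $\mathcal M$.}
If $T\le t_0+2$, then $\mathcal M(T)\lesssim\mathcal S(T)$ and we are
done. Otherwise let $t_0+2\le T'\le T$. For $|\mu|\le N$ and
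$|\nu|\le M-N$, the support condition and \eqref{hardy} give the crude
bound
\[
\sum_{k\le K}c_k\|\partial^\nu Z^\mu u_k\|_{LE_{T'}}
\lesssim T'^{N+2}\mathcal S(T').
\]
We interpolate between this and \eqref{boot}, using the interpolation
inequality for Sobolev norms on space-time regions of unit size, where
the weights are essentially constant. Since $4(N+2)/(M-N)=\eta$,
H\"older's inequality gives
\begin{equation}\label{interp}
\sum_{k\le K}c_k\sum_{|\mu|\le N,\,|\nu|\le4}
\|\partial^\nu Z^\mu u_k\|_{LE_{T'}}\lesssim\eps^{3/4}T'^{2\eta}.
\end{equation}

Now consider $\partial^\nu Z^\mu Q_k$ with $|\mu|\le N$ and $|\nu|\le3$.
In \eqref{structure}, let $V_1$ be the argument carrying the most vector
fields. The others carry at most $(N+3)/2\le N-n-1$. We use
\eqref{interp} for $V_1$, \eqref{decay} for $V_2$, and \eqref{tiny} for
the rest. The weights satisfy
\[
t^{3/4}m^{1/2}\cdot m\la x\ra^{-3/2}q^{-3/4}\approx t^{-3/4}q^{3/4}
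\lesssim t^{-1/4}q^{3/4}\la x\ra^{-1/2}.
\]
So the times $T'/2\le t\le T'$ contribute $O(\eps^{3/2}T'^{3\eta-1/4})$
to the $Y_T^*$ norms. Summing dyadically, we find
\[
\sum_{k\le K}c_k\sum_{|\mu|\le N,\,|\nu|\le3}
\|\partial^\nu Z^\mu Q_k\|_{Y_T^*}\lesssim\eps^{3/2}.
\]

Finally, let $\zeta(t)\in G^s$ vanish near $t_0$ and equal $1$ for
$t\ge t_0+1$. By \eqref{top}, Proposition \ref{propExt} applies to
$c_k\zeta u_k$ with $\Theta\lesssim\eps2^{-\sigma k/4}$. The functions
$(1-\zeta)u_k$ and $[\Box,\zeta]u_k$ are supported in a fixed bounded
set, and their total contribution is $O(\mathcal S(T))$. Summing over
$k$ gives $\mathcal M(T)\lesssim\eps T^\eta$, which proves Theorem
\ref{thm2}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main estimates on random domains}

In this section $n\ge3$, and $\Sigma$ is the boundary of a smooth,
bounded, connected domain, with $\mathbf e$ pointing into it. We perturb
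$\Sigma$ by \eqref{random}. Let $D$ be the resulting domain, $\Gamma$
its boundary, and $\mathbf n$ its outward normal. The domain shrinks
when any $\xi_{j,y}$ increases. The possible $h$ lie in a compact subset
of $C^\infty$, so elliptic estimates on $D$ have uniform constants.

Let $E_1\le E_2\le\cdots$ be the Dirichlet eigenvalues of $D$, with real
orthonormal eigenfunctions $\varphi_l$. By domain monotonicity,
$E_l\approx l^{2/n}$ uniformly.

\begin{proposition}\label{propEig}
There is a constant $A=A(n)$ such that almost surely, for all large $l$,
the maximum of $|\dn\varphi_l|$ on each component of $\Gamma$ is at
least $\exp(-(\log l)^A)$.
\end{proposition}

We use the abbreviations
\begin{gather*}
\varphi=\varphi_l,\qquad\lambda=E_l^{1/2},\qquad
r_0=l^{-1/n}\approx\lambda^{-1},\qquad\ell=\log l,\\
k_0=\lceil\ell^{2n+3}\rceil,\qquad W=k_0^{30},\qquad L=W/k_0=W^{29/30}.
\end{gather*}
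Rellich's identity $\int_\Gamma|\dn\varphi|^2\,x\cdot\mathbf n=2E_l$
shows that for large $l$,
\begin{equation}\label{rellich}
\max_\Gamma|\dn\varphi|\ge2.
\end{equation}

Probability enters only through the next two lemmas. The first uses the
fact that a very small bump is nearly a rank one perturbation. Rank one
interlacing plays a similar role for the Anderson model \cite{CGK}.

\begin{lemma}\label{lemGap}
There is a constant $C$ such that almost surely
$E_{l+1}-E_l\ge e^{-C\ell^{3/2}}$ for all large $l$.
\end{lemma}

\begin{proof}
Unit vectors in the span of $\varphi_1,\dots,\varphi_{l+1}$ have $C^2$
norm at most $l^C$. By \eqref{rellich}, there is thus a fixed family of
at most $l^C$ balls in $\Sigma$, of radius $l^{-C}$, such that every
normalized eigenfunction for $E_l$ satisfies $|\dn\varphi|\ge1$ on the
part of $\Gamma$ over one of them. Fix one of these balls and a bump of
\eqref{random} supported in it, of width $\eta=2^{-j}$ and height
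$a=2^{-j^{3/2}}$. Freeze all variables except its coefficient $\xi$.
The constants below do not depend on $j$.

Let $I$ be the set of $\xi\in[0,1]$ for which
$E_{l+1}-E_l<a\eta^{n+1}$ and some normalized eigenfunction for $E_l$
has $|\dn\varphi|\ge1$ over the ball. The function $E_l(\xi)$ is
nondecreasing. By analytic perturbation theory \cite[Ch.~VII]{Kato}, it
is analytic and of locally constant multiplicity away from finitely many
points. There Hadamard's variational formula holds for each normalized
eigenfunction. It gives $E_l'(\xi)\gtrsim a\eta^{n-1}$ almost everywhere
on $I$.

We claim that, for each $\xi_0\in[0,1]$,
\begin{equation}\label{interlace}
E_l(1)\le E_{l+1}(\xi_0)+l^Ca\eta^{n+1}.
\end{equation}
The domains for $\xi_0$ and $1$ are related by a diffeomorphism whose
derivative is $\mathrm{Id}+O(a/\eta)$, and which is the identity outside
a ball $B(x_0,C\eta)$ centered on the boundary. In the span of the first
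$l+1$ eigenfunctions at $\xi_0$, the condition $\dn v(x_0)=0$ defines a
subspace of dimension at least $l$. Its unit vectors satisfy
$|v|+|\nabla v|\le l^C\eta$ on that ball. Transplanting them changes the
Rayleigh quotient by at most $l^C(a/\eta)\eta^{n+2}$, and the min-max
principle gives \eqref{interlace}.

For $\xi_0\in I$ we now have
\[
a\eta^{n-1}|I\cap[\xi_0,1]|\lesssim E_l(1)-E_l(\xi_0)
\lesssim l^Ca\eta^{n+1}.
\]
Hence $|I|\lesssim l^C\eta^2$. Summing over the balls, we see that the
probability that $E_{l+1}-E_l<a\eta^{n+1}$ is $O(l^C\eta^2)$. This is
$O(l^{-2})$ when $j$ is a sufficiently large multiple of $\ell$. The
Borel--Cantelli lemma completes the proof.
\end{proof}

Cover $\Sigma$ by $O(l)$ fixed closed sets, so small that the parts of
$\Gamma$ over them have diameter less than $r_0$. We call these parts
\emph{cells}. When $E_l$ is simple and a bump has been chosen,
$\dot\varphi$ denotes the derivative of $\varphi$ with respect to its
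coefficient. We have
\begin{equation}\label{shape}
(\Delta+\lambda^2)\dot\varphi=-\dot E_l\varphi,\qquad
\dot\varphi|_\Gamma=b\,\dn\varphi,
\end{equation}
where the inward speed $b$ of the boundary is comparable to
$2^{-j^{3/2}}\chi(2^j(\cd-y))$. The next lemma says that where
$\dn\varphi$ is small, so is $\dn\dot\varphi$.

\begin{lemma}\label{lemDer}
Almost surely the following holds for all large $l$. For every bump with
$j\le W^{2/3}$ and every cell $\omega$ disjoint from its support,
\[
\|\dn\dot\varphi\|_{L^2(\omega)}\le
e^{W^{4/5}}\bigl(\|\dn\varphi\|_{L^2(\omega)}+e^{-2W}\bigr).
\]
\end{lemma}

\begin{proof}
Fix the bump and the cell, and freeze all variables except the
coefficient $\xi$. By Lemma \ref{lemGap}, we need only consider those
$\xi$ for which $E_l$ is at distance at least $e^{-C\ell^{3/2}}$ from
all other eigenvalues. Cover this set by $O(1/\rho)$ intervals of radius
$\rho=e^{-\ell^2}$, centered at points $\xi_0$ of the set.

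The domain for $\xi_0+z$ is the image of the one for $\xi_0$ under
$x\mapsto x+zV(x)$. Here $V$ is the bump times $\mathbf e$, extended
along the normals to $\Sigma$ with a fixed cutoff. These fields are
uniformly bounded in $C^\infty$ and vanish near $\omega$. The pulled back
Laplacians form a holomorphic family on $H^2\cap H^1_0$, whose
coefficients change by $O(|z|)$. The Riesz projection therefore continues
the normalized eigenfunction holomorphically to $|z|\le4\rho$, with
$H^2$ norm at most $l^C$. So $F(z)=\dn\varphi|_\omega$ is holomorphic on
this disc, with $L^2(\omega)$ norm at most $l^C$.

Let $P$ be the Taylor polynomial of $F$ of degree $d=\lceil3W\rceil$.
Then $\|F-P\|+\|F'-P'\|\le e^{-3W}$ for $|z|\le\rho$. In an orthonormal
basis of the span of its coefficients, $P$ has at most $d+1$ nonzero
components, with at most $d(d+1)$ roots in all. If $z$ is at distance at
least $e^{-W^{3/4}}$ from these roots, then
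$\|P'(z)\|\le de^{W^{3/4}}\|P(z)\|$, and the desired inequality follows.
The excluded $\xi$ have total measure $O(\rho^{-1}d^2e^{-W^{3/4}})$.
There are $O(l\,2^{nW^{2/3}})$ choices of bump and cell, so the failure
probabilities are summable in $l$.
\end{proof}

From now on we fix a domain for which Lemmas \ref{lemGap} and
\ref{lemDer} hold, and we take $l$ large. We need the following standard
form of unique continuation from the boundary.

\begin{lemma}\label{lemUC}
Let $y\in\Gamma$ and $0<r_1\le r_2<r_3$, where $r_3$ is small and
$\vartheta=(r_3-r_2)/r_3\ge r_3^{1/2}$. Suppose that
$(\Delta+\lambda^2)v=0$ and $|v|\le M$ in $D\cap B(y,r_3)$, that $v=0$
on $\Gamma\cap B(y,r_3)$, and that $r_1|\dn v|\le\epsilon$ on
$\Gamma\cap B(y,r_1)$. Then
\[
\sup_{D\cap B(y,r_2)}|v|\le C\vartheta^{-C}e^{\lambda r_3}
\epsilon^\theta M^{1-\theta},\qquad
\theta=\frac{c\,\vartheta}{\log(2r_3/r_1)}.
\]
\end{lemma}

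\begin{proof}
We may assume $\epsilon\le M$. The function $e^{\lambda x_0}v(x)$ is
harmonic in $n+1$ variables. H\"older stability for the Cauchy problem
(\cite[Lemma 4.3]{Lin}, \cite{ARRV}), rescaled to size $r_1$, bounds it
by $Ce^{\lambda r_3}\epsilon^cM^{1-c}$ within distance $cr_1$ of
$(0,y)$. Its odd reflection in boundary normal coordinates solves a
divergence form elliptic equation with Lipschitz coefficients. We choose
the coordinates to be orthonormal at $(0,y)$. Distances to this point
then change by $O(r_3^2)$, which is small compared with $r_3-r_2$.

Let $\mathcal H(r)$ be the mean square of the reflected function on the
sphere of radius $r$. The almost monotonicity of the frequency function
\cite{GL} gives, for $r<r'<r''$,
\[
\mathcal H(r')\le C\mathcal H(r)^{\theta'}\mathcal H(r'')^{1-\theta'},
\qquad\theta'=c\,\frac{\log(r''/r')}{\log(r''/r)}.
\]
Take $r=cr_1$, and let $r',r''$ trisect $[r_2,r_3]$. Passing from
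$\mathcal H(r')$ to the supremum on the smaller ball costs a power of
$\vartheta^{-1}$.
\end{proof}

For $0\le k\le k_0$, define the thickened level sets
\[
X_k=\bigcup_{j=0}^k\ \bigcup_{|\dn\varphi(x)|\ge e^{-jL}}
\Gamma\cap B\bigl(x,(k-j+1)r_0\bigr).
\]
Then $X_0\ne\emptyset$ by \eqref{rellich}, and $|\dn\varphi|<e^{-kL}$
off $X_k$. Also, $X_{k+1}$ contains the $r_0$-neighborhood of $X_k$ in
$\Gamma$. The next lemma is the approximate block diagonality mentioned
in the introduction.

\begin{lemma}\label{lemBlock}
Let $k\le k_0-3$. Suppose that $g\in C^\infty(\Gamma)$ vanishes on
$X_{k+3}$, that $\|g\|_{C^i}\le C_i\lambda^{i+n}$ for each $i$, and that
$\int_\Gamma g\,\dn\varphi=0$. Let $v$ be the solution of
\[
(\Delta+\lambda^2)v=0\ \text{ in }D,\qquad v|_\Gamma=g,\qquad
\int_Dv\varphi=0.
\]
Then $\|v\|_{C^2}\le e^{C\ell^{3/2}}$, and $|\dn v|\le e^{-\ell^2}$ on
$X_k$.
\end{lemma}

\begin{proof}
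Existence and the $C^2$ bound follow from the Fredholm alternative,
Lemma \ref{lemGap} and elliptic regularity. We may take $g$ real. Fix
$j\le k$ and $x\in\Gamma$ with $|\dn\varphi(x)|\ge e^{-jL}$.

We first find a ball near $x$ on which $\dn\varphi$ is not much smaller
than at $x$. Let $M(r)=\sup_{D\cap B(x,r)}|\varphi|$. For $r\le r_0$,
the gradient estimate gives $re^{-jL}\lesssim M(r)\le l^C$. Since
$jL\le W$, one of the radii $r=4^{-i}r_0$, $2\le i\le\sqrt W$, satisfies
$M(4r)\le e^{C\sqrt W}M(r)$. Lemma \ref{lemUC}, with radii $r,r,2r$,
gives a point $y\in\Gamma\cap B(x,r)$ with
$|\dn\varphi(y)|\ge e^{-C\sqrt W}M(4r)/r$. On $B(x,2r)$, the Lipschitz
constant of $\dn\varphi$ is $O(M(4r)/r^2)$. Hence there is
$r_1=e^{-C'\sqrt W}\le r/2$ such that
\begin{equation}\label{bright}
|\dn\varphi|\ge e^{-C\sqrt W-kL}\quad\text{on }\Gamma\cap B(y,2r_1).
\end{equation}

Next we show that $|\dn v|\le\epsilon=e^{-W^{3/5}}$ on
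$\Gamma\cap B(y,r_1)$. Suppose that this fails at some point, and take a
bump of width $\approx\epsilon^2$ within distance $C\epsilon^2$ of that
point. On its support, \eqref{bright} holds and $|\dn v|\ge\epsilon/2$,
and both normal derivatives have constant sign. Its index is
$O(W^{3/5})$, so its height is at least $e^{-CW^{9/10}}$ and Lemma
\ref{lemDer} applies to it. By \eqref{shape}, Green's formula and
$\int v\varphi=0$,
\[
\int_\Gamma b\,\dn\varphi\,\dn v=\int_\Gamma g\,\dn\dot\varphi.
\]
The left side has modulus at least $e^{-CW^{9/10}-kL}$. The cells
meeting the support of $g$ are disjoint from $X_{k+2}$, and hence from
the bump. By Lemma \ref{lemDer}, the right side has modulus at most
$l^Ce^{W^{4/5}-(k+2)L}$. As $L=W^{29/30}$, this is a contradiction.

Finally we apply Lemma \ref{lemUC} to $v$ at $y$, with radii $r_1$,
$(k-j+2)r_0$ and $(k-j+3)r_0$. The largest ball meets $\Gamma$ inside
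$X_{k+3}$, where $v=0$. We have $\theta\gtrsim(k_0\sqrt W)^{-1}$, so
$\epsilon^\theta\le e^{-ck_0^2}$, while the other factors are at most
$e^{Ck_0}$. The gradient estimate now gives $|\dn v|\le e^{-\ell^2}$ on
$\Gamma\cap B(x,(k-j+1)r_0)$. These sets cover $X_k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propEig}]
Since $k_0r_0\to0$ and $k_0L=W$ is bounded by a power of $\ell$, it
suffices to show that $X_{k_0}=\Gamma$. Suppose not.

\smallskip\noindent\emph{Step 1: Choice of a level.}
Let $\Gamma'$ range over the components of $\Gamma$. The function
\[
k\mapsto\sum_{\Gamma'}\log
\frac{|\Gamma'\cap X_k|+\lambda^{-n}}{|\Gamma'\setminus X_k|+\lambda^{-n}}
\]
is nondecreasing and is $O(\ell)$. So there is $1\le k\le k_0-5$ such
that it increases by $O(\ell/k_0)$ between $k-1$ and $k+5$. For this $k$,
\begin{equation}\label{thin}
|X_{k+5}\setminus X_{k-1}|\lesssim\frac\ell{k_0}(\gamma+\lambda^{-n}),
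\qquad
\gamma=\sum_{\Gamma'}\min(|\Gamma'\cap X_k|,|\Gamma'\setminus X_k|).
\end{equation}
Let $Y=X_{k+4}\setminus X_k$. Choose a smooth $0\le w\le1$ on $\Gamma$
which equals $1$ on $X_{k+3}$, vanishes off $X_{k+4}$, and satisfies
$\|w\|_{C^i}\le C_i\lambda^i$. For solutions $p,\tilde p$ of
$(\Delta+\lambda^2)p=0$ near $\overline D$, set
\[
\Phi(p,\tilde p)=\int_\Gamma w\,(\tilde p\,\dn p-p\,\dn\tilde p).
\]

Suppose that $p$ satisfies
\begin{equation}\label{conditions}
\|p\|_{C^i(\Gamma)}\le C_i\lambda^{i+n},\qquad
\int_\Gamma(1-w)p\,\dn\varphi=0,\qquad|p|\le e^{-\ell^2}\ \text{ on }Y,
\end{equation}
and that $\tilde p$ does too. Let $v,\tilde v$ be the solutions in Lemma
\ref{lemBlock} with boundary values $(1-w)p$ and $(1-w)\tilde p$.
Green's formula for the pairs $(p,\tilde p)$, $(p,\tilde v)$,
$(v,\tilde p)$ and $(v,\tilde v)$ gives
\begin{align*}
\Phi(p,\tilde p)=\int_\Gamma(v\,\dn\tilde p-\tilde v\,\dn p)
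&=\int_\Gamma(\tilde p\,\dn v-p\,\dn\tilde v)\\
&=\int_\Gamma w\,(\tilde p\,\dn v-p\,\dn\tilde v).
\end{align*}
In the last integral, the normal derivatives are small on $X_k$, and
$p,\tilde p$ are small on $Y$. Hence
\begin{equation}\label{vanish}
|\Phi(p,\tilde p)|\le e^{-\ell^2/2}.
\end{equation}

\smallskip\noindent\emph{Step 2: The set $Y$ is not empty.}
Otherwise $X_k$ is a nonempty proper union of components, and $w$ is its
characteristic function. Replacing $w$ by $1-w$ only changes the sign of
$\Phi$. Thus $\pm\Phi$ is an integral over a nonempty union of inner
components, each of which bounds a hole in $D$. Let $z$ be a point in one
of these holes, at distance $\gtrsim1$ from $\Gamma$, and let
$\mathcal E$ be the outgoing fundamental solution with pole at $z$. Let
$p$ and $\tilde p$ range over the spans of
\[
\cos\lambda(x_1-z_1),\ \sin\lambda(x_1-z_1),\ \sin\lambda(x_2-z_2)
\quad\text{and}\quad
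\mathcal E,\ \lambda^{-1}\partial_1\mathcal E,\
\lambda^{-1}\partial_2\mathcal E,
\]
respectively. By Green's representation formula, the matrix of $\Phi$ in
these bases is diagonal with entries $\pm1$. Its restriction to any pair
of two dimensional subspaces of $\mathbb C^3$ therefore has norm $1$.
For unit coefficient vectors, \eqref{conditions} imposes only one linear
condition. This contradicts \eqref{vanish}.

\smallskip\noindent\emph{Step 3: The form $\Phi$ is close to one of
small rank.}
Take a maximal $r_0$-separated subset of $Y$. The surface balls of radius
$r_0/2$ about its points are disjoint and lie in
$X_{k+5}\setminus X_{k-1}$. By \eqref{thin}, it follows that
$\gamma\ge\lambda^{1-n}$, that $|Y|=o(\gamma)$, and that the subset has
$O(\ell k_0^{-1}\lambda^{n-1}\gamma)$ points.

We regard $\Phi$ as a form on $L^2(S^{n-1})$ by associating to a density
$a$ the solution
\[
p(x)=\int_{S^{n-1}}e^{i\lambda x\cdot\omega}a(\omega)\,d\omega.
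\]
For $\|a\|_2\le1$, its directional derivatives of order $j$ are at most
$C\lambda^j$. Require that $p$ vanish to order $\lceil\ell^2\rceil$ at
each point of the subset, and that it satisfy the second condition in
\eqref{conditions}. By Taylor's theorem, \eqref{conditions} then holds on
the unit ball of a subspace of codimension
\begin{equation}\label{codim}
d\lesssim\ell^{2n+1}k_0^{-1}\lambda^{n-1}\gamma
\le\ell^{-2}\lambda^{n-1}\gamma.
\end{equation}

Let $\|\cd\|_{S_p}$ denote the Schatten norms. Let $T_0a=p|_\Gamma$ and
$T_1a=\dn p$, as operators into $L^2(\Gamma)$. Then
$\|\Phi\|_{S_1}\le2\|T_0\|_{S_2}\|T_1\|_{S_2}\lesssim\lambda$. By
\eqref{vanish}, the compression of $\Phi$ to our subspace thus has $S_2$
norm $O(e^{-\ell^2/5})$. The difference between $\Phi$ and this
compression has rank at most $2d$, and its $S_4$ norm is at most
$2\|\Phi\|_{S_4}$. Therefore
\begin{equation}\label{rank}
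\|\Phi\|_{S_2}\lesssim d^{1/4}\|\Phi\|_{S_4}+e^{-\ell^2/5}.
\end{equation}

\smallskip\noindent\emph{Step 4: An upper bound in $S_4$.}
For solutions on all of $\R^n$, Green's formula holds on each $\Gamma'$
separately. So we may subtract $0$ or $1$ from $w$ on each component
without changing $\Phi$. We can thus replace $w$ by a bounded function
which vanishes off a set $G$ of measure at most
$\gamma+|Y|\lesssim\gamma$. The kernel of $T_0T_0^*$ is
$O((1+\lambda|x-y|)^{-(n-1)/2})$, and so
\[
\|1_GT_0\|_{S_4}^4\lesssim\int_G\int_\Gamma(1+\lambda|x-y|)^{1-n}\,dy\,dx
\lesssim\gamma\lambda^{1-n}\ell.
\]
The restriction theorem for Neumann data (\cite{Tataru}, \cite{Tacy})
states that $\|\dn p\|_{L^2(\Gamma)}\lesssim\lambda\|p\|_{L^2(\mathcal U)}$
if $(\Delta+\lambda^2)p=0$ in a fixed neighborhood $\mathcal U$ of a
compact smooth hypersurface $\Gamma$. Since
$\|p\|_{L^2(\mathcal U)}\lesssim\lambda^{(1-n)/2}\|a\|_2$, we get
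$\|T_1\|\lesssim\lambda^{(3-n)/2}$. Thus
\begin{equation}\label{S4}
\|\Phi\|_{S_4}^4\lesssim\|T_1\|^4\|1_GT_0\|_{S_4}^4
\lesssim\lambda^{7-3n}\gamma\ell.
\end{equation}

\smallskip\noindent\emph{Step 5: A lower bound in $S_2$.}
Let $V(\zeta)=\int_\Gamma e^{ix\cdot\zeta}w\,\mathbf n\,dS$. The kernel
of $\Phi$ is
$i\lambda(\omega-\tilde\omega)\cdot V(\lambda(\omega+\tilde\omega))$.
On the unit ball, the density of $\xi=\omega+\tilde\omega$ is comparable
to $|\xi|^{-1}$. Given $\xi$, the vector $\omega-\tilde\omega$ is
uniformly distributed on the sphere of radius $(4-|\xi|^2)^{1/2}$ in
$\xi^\perp$. Consequently
\begin{equation}\label{HS}
\|\Phi\|_{S_2}^2\gtrsim\lambda^{3-n}
\int_{|\zeta|\le\lambda}|\zeta\wedge V(\zeta)|^2\la\zeta\ra^{-3}\,d\zeta.
\end{equation}

The tangential fields
$\mathcal T_{ij}=\mathbf n_j\partial_i-\mathbf n_i\partial_j$ are
skew-adjoint on $\Gamma$, and $\sum_{i<j}\mathcal T_{ij}^2=\Delta_\Gamma$.
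Up to factors of modulus one, the components of $\zeta\wedge V$ are the
Fourier transforms of the measures $(\mathcal T_{ij}w)\,dS$. The trace
map $H^{3/2}(\R^n)\to H^1(\Gamma)$ is onto. By duality, the integral in
\eqref{HS}, extended over all of $\R^n$, is therefore
\[
\gtrsim\sum_{i<j}\|\mathcal T_{ij}w\|_{H^{-1}(\Gamma)}^2
\gtrsim\|\Delta_\Gamma w\|_{H^{-2}(\Gamma)}^2
\gtrsim\|w-\bar w\|_{L^2(\Gamma)}^2\ge\tfrac14(\gamma-|Y|),
\]
where $\bar w$ is the mean of $w$ on each component. On the other hand,
the trace inequality
$\int_{|\zeta|\le\rho}|\widehat{F\,dS}|^2\,d\zeta\lesssim
\rho\|F\|_{L^2(\Gamma)}^2$
shows that the region $|\zeta|\ge\lambda$ contributes
$O(\lambda^{-2}\|\nabla w\|_{L^2(\Gamma)}^2)=O(|Y|)$. Since
$|Y|=o(\gamma)$, we obtain
\begin{equation}\label{S2}
\|\Phi\|_{S_2}^2\gtrsim\lambda^{3-n}\gamma.
\end{equation}

As $\gamma\ge\lambda^{1-n}$, the last term in \eqref{rank} is negligible.
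Then \eqref{S4} and \eqref{S2} give
$d\gtrsim\ell^{-1}\lambda^{n-1}\gamma$, which contradicts \eqref{codim}
for large $l$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thm3}}

We apply the previous section to $(\ext)\cap\{|x|<20\}$. The outer sphere
is also perturbed, with $h_0=0$ there and with additional independent
variables. By Fubini's theorem, almost every $\K_h$ is the inner boundary
of a domain $D$ for which Proposition \ref{propEig} and Lemma
\ref{lemGap} hold. Fix such an obstacle. We may assume that $A\ge2$.

By complex conjugation it suffices to consider large positive $\tau$. Let
$u=R(\tau)F$, where $F$ is supported in $\B_{10}$ and
$\|u\|_{L^2(\B_{15})}=1$. We shall derive a contradiction from
\begin{equation}\label{Fsmall}
\|F\|_2\le\exp(-(\log\tau)^{A+1}).
\end{equation}

As in \cite[\S2]{Burq}, we first show that
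\begin{equation}\label{outer}
\|u\|_{L^2(13<|x|<15)}^2\lesssim\|F\|_2+e^{-c\tau}.
\end{equation}
For $r\ge10$, each spherical harmonic coefficient of $r^{(n-1)/2}u$ has
the form $\psi(r)=a(\pi\tau r/2)^{1/2}H_\nu^{(1)}(\tau r)$, with
$\nu\ge1/2$. Green's formula gives $\tau\sum|a|^2\le\|F\|_2$. By
\cite[\S13.74]{Watson}, the function
$(z^2-\nu^2)^{1/2}|H_\nu^{(1)}(z)|^2$ increases to $2/\pi$ for
$z\ge\nu$, and $z|H^{(1)}_\nu(z)|^2$ is nonincreasing. If $\nu\le12\tau$,
the first fact gives $|\psi(r)|\lesssim|a|$ for $r\ge13$. If
$\nu\ge12\tau$, Bessel's equation gives
$(|\psi|^2)''\ge c\tau^2|\psi|^2$ on $[10,11]$. With the second fact,
this yields $|\psi(r)|^2\lesssim e^{-c\tau}\int_{10}^{11}|\psi|^2$ for
$r\ge11$. Summing over the harmonics proves \eqref{outer}.

Let $\tilde\chi$ be a cutoff which equals $1$ for $|x|\le13.5$ and
vanishes for $|x|\ge14.5$. Set
$\epsilon=\exp(-\frac13(\log\tau)^{A+1})$. By \eqref{Fsmall},
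\eqref{outer} and interior regularity,
\[
\|\tilde\chi u\|_{L^2(D)}\ge\tfrac12,\qquad
\|(\Delta+\tau^2)\tilde\chi u\|_{L^2(D)}\le\epsilon.
\]
Hence $\tau^2$ is within $2\epsilon$ of an eigenvalue $E_l$, where
$l\approx\tau^n$. By Lemma \ref{lemGap}, $\tilde\chi u$ differs from a
multiple of $\varphi_l$ by at most $\epsilon e^{C\ell^{3/2}}$ in
$L^2(D)$. It follows that
$\|\varphi_l\|_{L^2(D\cap\{|x|>15\})}\lesssim\epsilon e^{C\ell^{3/2}}$.
By elliptic regularity, $|\dn\varphi_l|\le\epsilon e^{C\ell^{3/2}}$ on
the outer component of $\Gamma$. For large $\tau$ this contradicts
Proposition \ref{propEig}.

Thus the cutoff resolvent has norm at most $\exp((\log\tau)^{A+1})$ for
large $\tau$, and Theorem \ref{thm3} holds with $A_n=A+2$. Since this
bound implies \eqref{subexp} for every $s>1$, Theorem \ref{thm1} follows
from Theorem \ref{thm2}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
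\end{document}
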